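\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Set}[2]{\{\,#1\mid#2\,\}}

\begin{document}

\title{Growth spectra of relatively hyperbolic special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a virtually compact special group that is hyperbolic, or hyperbolic relative to virtually abelian subgroups.
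We prove that, for every finite generating set, every real number between $1$ and the exponential growth rate of $G$ is the relative exponential growth rate of a subgroup.
This applies to all cubulated hyperbolic groups and all limit groups.
The analogous statement holds for every geometric action of $G$, and for right-angled Artin groups with their standard generators.
As an application, we obtain in every dimension $n$ a closed hyperbolic manifold whose covers realize all critical exponents in $[0,n-1]$.
In contrast, we construct hyperbolic groups whose set of relative growth rates has arbitrarily many gaps.
\end{abstract}

\maketitle

\section{Introduction}

The study of the growth of a subgroup in the metric of an ambient group goes back to the work of Grigorchuk~\cite{Grigorchuk80} and Cohen~\cite{Cohen82} on amenability.
Given a group $G$ with a finite generating set $X$ and a subgroup $H \leq G$, let $\beta^X_H(n)$ be the number of elements of $H$ of length at most $n$ with respect to $X$.
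The \emph{relative exponential growth rate} of $H$ is
\[
e(H,X) = \limsup_{n \to \infty} \sqrt[n]{\beta^X_H(n)}.
\]
Olshanskii~\cite{Olshanskii17} showed that this is a limit when $G$ is free.
Using his classification of subgroups of relatively hyperbolic groups, Schesler~\cite[Theorem~1.4]{Schesler} extended this to all relatively hyperbolic groups whose peripheral subgroups have subexponential growth, and in particular to limit groups.
Knowing that these limits exist, one would like to know their values.

\begin{question}\label{que:intro}
Which numbers occur as relative exponential growth rates of subgroups of $G$?
\end{question}

It is useful to allow more general metrics.
Suppose that $G$ acts \emph{geometrically}, i.e.\ properly, cocompactly and by isometries, on a proper geodesic space $Y$ with base point $o$.
The \emph{growth exponent} of $H \leq G$ is
\[
\omega(H) = \limsup_{n \to \infty} \frac{1}{n} \log \abs{\Set{h \in H}{d(o,ho) \leq n}},
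\]
and the \emph{growth spectrum} of the action is $\Spec(G,Y) = \Set{\omega(H)}{H \leq G}$.
For a Cayley graph we have $\omega(H) = \log e(H,X)$.
For hyperbolic space, $\omega(H)$ is the classical critical exponent.

The spectrum need not be all of $[0,\omega(G)]$.
Coulon, Dal'Bo and Sambusetti~\cite{CDS18} proved that $\omega(G)$ is an isolated point of the spectrum if $Y$ is a Cayley graph of a hyperbolic group with property~(T); see~\cite{CDST,SY26} for further results on this gap.
In the other direction, Louvaris, Wise and Yehuda~\cite{LWY24} showed that the spectrum of a free group with its standard generators is dense in $[0,\omega(G)]$, and Tim\'ar~\cite{Timar26} gave a second proof.
Recently Coulon, Louvaris, Wise and Yehuda~\cite{CLWY26} proved that the spectrum is the whole interval for free groups and closed surface groups, and that it contains the lower half of the interval for every hyperbolic group.
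The upper half cannot in general be reached through free subgroups.
Indeed, by a theorem of Bowen~\cite{Bowen15}, the critical exponents of discrete free groups of isometries of $\mathbb{H}^n$ are bounded away from $n-1$ when $n \geq 4$ is even.

Our main result answers Question~\ref{que:intro} for a large class of groups, with no restriction on their dimension.
A group is called \emph{compact special} if it is the fundamental group of a compact special cube complex in the sense of Haglund and Wise~\cite{HW08}.

\begin{theorem}\label{introthm:main}
Let $G$ be a group that acts geometrically on a proper geodesic space $Y$.
Suppose that one of the following conditions holds:
\begin{enumerate}
\item[\rm{1)}] $G$ is virtually compact special and hyperbolic relative to a possibly empty collection of virtually abelian subgroups.
\item[\rm{2)}] $G$ is a right-angled Artin group and $Y$ is its standard Cayley graph.
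\end{enumerate}
Then $\Spec(G,Y) = [0,\omega(G)]$.
Moreover, the growth exponents of finitely generated undistorted subgroups are dense in this interval.
\end{theorem}

By the work of Agol~\cite{Agol13} and Wise~\cite{Wise21}, the first condition is satisfied by many familiar groups.

\begin{corollary}\label{introcor:limit}
Let $G$ be a hyperbolic group that acts geometrically on a $\mathrm{CAT}(0)$ cube complex, a limit group, or the fundamental group of a hyperbolic $3$-manifold of finite volume.
Let $X$ be a finite generating set of $G$.
Then for every $a \in [1,e(G,X)]$ there is a subgroup $H \leq G$ with $\lim_{n \to \infty} \sqrt[n]{\beta^X_H(n)} = a$.
\end{corollary}

For actions on hyperbolic space we obtain the following.
Note that closed arithmetic hyperbolic manifolds of simplest type exist in every dimension $n \geq 2$.

\begin{corollary}\label{introcor:kleinian}
Let $M$ be a closed hyperbolic $n$-manifold, $n \geq 2$.
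Suppose that $n = 3$ or that $M$ is arithmetic of simplest type.
Then the following hold:
\begin{enumerate}
\item[\rm{1)}] Every number in $[0,n-1]$ is the critical exponent of a subgroup of $\pi_1(M)$.
\item[\rm{2)}] The Hausdorff dimensions of the limit sets of convex cocompact subgroups of $\pi_1(M)$ are dense in $[0,n-1]$.
\item[\rm{3)}] Every number in $[0,(n-1)^2/4]$ is the bottom of the spectrum of the Laplacian on some connected cover of $M$.
\end{enumerate}
\end{corollary}

In view of these results and of the gap caused by property~(T), one might expect the growth spectrum of a hyperbolic group to consist of an interval and at most one further point.
This is not the case.

\begin{theorem}\label{introthm:gaps}
For every $k \in \N$ there is a hyperbolic group with a Cayley graph whose growth spectrum has more than $k$ connected components.
\end{theorem}

To prove Theorem~\ref{introthm:main}, we take a finite cover of a special cube complex in which all hyperplanes have wide collars, and cut it along one hyperplane at a time.
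At the start we have a subgroup of finite index, and at the end only trivial groups remain.
The main step, Proposition~\ref{prop:cutting}, shows that above $\omega(G)/2$ a single cut changes the growth exponent only slightly, however large the hyperplane is.
The idea of moving between subgroups in small steps is familiar from the case of free groups~\cite{Timar26,CLWY26}.
Our estimate rests on a uniform one-sided form of Grigorchuk's cogrowth formula, versions of which are known for hyperbolic groups~\cite{CDST,SY26}.
The remaining steps use ping-pong with a contracting element, as in~\cite{Yang19}, and the Poincar\'e series of a free product, as in~\cite{DOP00}.

\section{Preliminaries}

\subsection{Growth exponents}
Throughout the paper, $G$ acts geometrically on a proper geodesic space $Y$ with base point $o$.
We write
\[
\abs{g} = d(o,go), \qquad B(n) = \Set{g \in G}{\abs{g} \leq n}, \qquad \omega_G = \omega(G),
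\]
and we fix $\rho > 0$ such that every point of $Y$ lies within distance $\rho$ of $Go$.
The series $\sum_{h \in H} e^{-s\abs{h}}$ converges for $s > \omega(H)$ and diverges for $s < \omega(H)$.
The number $\omega(H)$ does not change if $H$ is replaced by a conjugate or by a subgroup of finite index.

\subsection{Special cube complexes}
Suppose that $G$ is compact special.
Then $G$ is torsion-free, and it acts freely and cocompactly on a $\mathrm{CAT}(0)$ cube complex $Q$ such that the stabilizer of every hyperplane is separable in $G$, see~\cite{HW08}.
We use the combinatorial metric on $Q$.
The distance between two hyperplanes is the least distance between endpoints of edges dual to them.

Recall that intersections of halfspaces are convex.
Moreover, if $C$ is a convex subcomplex and $x$ is a vertex, then no hyperplane that crosses $C$ separates $x$ from its nearest vertex in $C$.
We call a subgroup of $G$ \emph{convex} if it preserves a convex subcomplex of $Q$ and acts cocompactly on it.
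Convex subgroups are finitely generated and undistorted.

\begin{lemma}\label{lem:collars}
For every $R > 0$ there is a subgroup $\Gamma \leq G$ of finite index such that any two distinct hyperplanes in the same $\Gamma$-orbit have distance greater than $R$.
\end{lemma}
\begin{proof}
The stabilizer $G_W$ of a hyperplane $W$ has finitely many orbits of edges dual to $W$.
Hence the elements $g \notin G_W$ for which $W$ and $gW$ have distance at most $R$ form finitely many double cosets $G_W g_i G_W$.
By separability there is a subgroup of finite index that contains $G_W$ and none of the $g_i$.
It is then disjoint from these double cosets.
We intersect these subgroups over representatives $W$ of the finitely many $G$-orbits of hyperplanes, and let $\Gamma$ be the normal core of the intersection.
\end{proof}

\subsection{Contracting elements}\label{subsec:contracting}
For a closed subset $Z \subseteq Y$, let $\pi_Z(x)$ denote the set of points of $Z$ nearest to $x$.
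An element $f \in G$ is \emph{contracting} if $n \mapsto f^n o$ is a quasi-isometric embedding and there is some $c > 0$ such that every geodesic at distance at least $c$ from $A = \langle f \rangle o$ projects to a subset of $A$ of diameter at most $c$.

Suppose that $G$ is torsion-free.
Then a contracting element lies in a unique maximal virtually cyclic subgroup, which is infinite cyclic.
We always assume that $f$ generates this subgroup.
The translates of $A$ are called \emph{axes}.
After enlarging $c$, the following hold; see~\cite[Section~2]{Coulon22}, \cite[Section~2]{Yang19} and~\cite[Lemma~2.5]{Sisto18}.
\begin{enumerate}
\item[(C1)] Let $p \in \pi_A(x)$ and $q \in \pi_A(y)$. Then $d(p,q) \leq d(x,y) + c$.
If $d(p,q) > c$, then every geodesic from $x$ to $y$ passes within distance $c$ of $p$, and
\[
d(x,y) \geq d(x,p) + d(p,q) + d(q,y) - c.
\]
\item[(C2)] If $g \notin \langle f \rangle$, then $\diam \pi_A(gA) \leq c$.
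\item[(C3)] If $A',A''$ are distinct axes and $x \in Y$, then at least one of the sets $\pi_{A'}(\{x\} \cup A'')$ and $\pi_{A''}(\{x\} \cup A')$ has diameter at most $c$.
\end{enumerate}
A non-cyclic right-angled Artin group that is not a direct product contains a contracting element for the action on its standard Cayley graph~\cite{BC12,Genevois20}.

\subsection{Relatively hyperbolic groups}
Suppose that $G$ is hyperbolic relative to $H_\Lambda = \Set{H_\lambda}{\lambda \in \Lambda}$.
Then $\Lambda$ is finite and each $H_\lambda$ is finitely generated and undistorted~\cite{Osin06}.
We refer to the sets $gH_\lambda o$ as \emph{peripheral sets}.
The space $Y$ is asymptotically tree-graded with respect to them~\cite{DS05}.
We need the following facts, which can be found in~\cite{DS05,Drutu09}, \cite{Sisto13} and~\cite{Osin06b}, respectively.
\begin{enumerate}
\item[(R1)] There are $\sigma,\delta > 0$ such that every geodesic triangle in $Y$ has one of two forms.
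Either some ball of radius $\sigma$ meets all three sides.
Or the closed $\sigma$-neighbourhood of some peripheral set meets all three sides, and the two sides issuing from any vertex first enter this neighbourhood at points of distance at most $\delta$.
\item[(R2)] For every $\kappa \geq 1$ there is some $D > 0$ with the following property.
If $x,y \in Y$ project to points $p,q$ of a peripheral set with $d(p,q) \geq D$, then every $(\kappa,\kappa)$-quasi-geodesic from $x$ to $y$ passes within distance $D$ of $p$.
\item[(R3)] If $G$ is infinite and torsion-free and each $H_\lambda$ is proper, then there is a maximal infinite cyclic subgroup $\langle f \rangle$ such that $G$ is hyperbolic relative to $H_\Lambda \cup \{\langle f \rangle\}$.
\end{enumerate}
By (R2), the element $f$ in (R3) is contracting.

\section{The ball intersection condition}

In this section we show that the growth exponents of convex subgroups are dense in the upper half of $[0,\omega_G]$.

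\subsection{Intersections of balls}
In a tree, two balls intersect in a ball whose radius is half the length of their overlap.
We only need the counting estimate that results from this.

\begin{definition}\label{def:ball}
The action of $G$ on $Y$ satisfies the \emph{ball intersection condition} if for every $\varepsilon > 0$ there is some $C > 0$ such that
\[
\abs{B(n) \cap gB(m)} \leq C \exp\Bigl(\varepsilon n + \frac{\omega_G}{2}\bigl(n + m - \abs{g}\bigr)\Bigr)
\]
for all $g \in G$ and all $n,m \geq 0$.
\end{definition}

\begin{lemma}\label{lem:ball}
The ball intersection condition holds if $G$ is hyperbolic relative to virtually abelian subgroups.
It also holds if $G$ is a right-angled Artin group and $Y$ is its standard Cayley graph.
\end{lemma}
\begin{proof}
Let $r = \min\{n,(n+m-\abs{g})/2\}$.
We show that every $u \in B(n) \cap gB(m)$ can be written as $u = ab$, where $\abs{b} \leq r + O(1)$ and $a$ lies in a set that depends only on $g$ and $n$ and whose size is bounded by a fixed polynomial in $n$.
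This suffices, since there are at most $O(e^{(\omega_G + \varepsilon/2)r})$ choices for $b$.

In the case of a right-angled Artin group, $Y$ is a median graph.
Let $a$ be the median of $1$, $u$ and $g$.
Then $\abs{a^{-1}u} = (\abs{u} + \abs{u^{-1}g} - \abs{g})/2 \leq r$.
The element $a$ lies in $B(n)$ and in the interval between $1$ and $g$.
This interval embeds isometrically into $\Z^d$, where $d$ is the dimension of the Salvetti complex~\cite{BCGNW09}.
Hence there are at most $(2n+1)^d$ choices for $a$.

In the relatively hyperbolic case we may assume that $\delta \geq 2\sigma$ in (R1).
Fix a geodesic $\gamma$ from $o$ to $go$ and complete it to a geodesic triangle with third vertex $uo$.
By (R1) there are points $p,q$ on the side $[o,uo]$ such that $p$ is $\delta$-close to $\gamma$, the point $q$ is $\delta$-close to the side $[uo,go]$, and either $p = q$ or both points are $\delta$-close to a common peripheral set.
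Travelling from $o$ to $q$, then to the side $[uo,go]$, and then to $go$, we see that
\[
\abs{g} \leq n + m - 2d(q,uo) + 2\delta.
\]
Since also $d(q,uo) \leq n$, we get $d(q,uo) \leq r + \delta$.
Choose $a_0,a \in G$ such that $a_0o$ and $ao$ lie within distance $\rho + \delta$ of $p$ and $q$, respectively, and such that $a_0^{-1}a$ is trivial or lies in some $H_\lambda$.
Then $\abs{a^{-1}u} \leq r + O(1)$.
The point $a_0o$ is at bounded distance from the initial segment of $\gamma$ of length at most $n + \delta$, which leaves $O(n+1)$ choices for $a_0$.
Moreover $\abs{a_0^{-1}a} \leq n + O(1)$.
As the groups $H_\lambda$ are undistorted and virtually abelian, there are polynomially many choices for $a_0^{-1}a$.
\end{proof}

\subsection{Operators on coset spaces}
For $H \leq G$ and $n \geq 0$, let $M_H(n)$ be the operator on $\ell^2(H \backslash G)$ given by
\[
(M_H(n)\varphi)(Hx) = \sum_{u \in B(n)} \varphi(Hxu).
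\]
It is self-adjoint, its matrix entries are non-negative, and its norm is at most $\abs{B(n)}$.
The important point in the following lemma is that $C$ does not depend on $H$.

\begin{lemma}\label{lem:operator}
The operators $M_H(n)$ have the following properties.
\begin{enumerate}
\item[\rm{1)}] If $n > 2\rho$, then $(n-2\rho)\,\omega(H) \leq \log \norm{M_H(n)}$.
\item[\rm{2)}] Suppose that the ball intersection condition holds.
Then for every $\varepsilon > 0$ there is some $C > 0$ such that for all $H \leq G$ and all $n \geq 0$ we have
\[
\norm{M_H(n)} \leq C \exp\bigl((\max\{\omega(H),\omega_G/2\} + \varepsilon)\,n\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N_k(g)$ be the number of $k$-tuples in $B(n)$ whose product is $g$.
The diagonal entry of $M_H(n)^k$ at the coset $Hx$ equals
\begin{equation}\label{eq:diagonal}
\sum_{h \in x^{-1}Hx} N_k(h).
\end{equation}
By subdividing a geodesic, we see that $N_k(g) \geq 1$ whenever $\abs{g} \leq k(n-2\rho)$.
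Thus $\abs{H \cap B(k(n-2\rho))} \leq \norm{M_H(n)}^k$ for all $k$, which proves 1).

For 2), let $C_0$ be the constant of Definition~\ref{def:ball} for $\varepsilon/2$, and put
\[
\theta = (2n+2)\,C_0\, e^{\omega_G/2} e^{\varepsilon n/2}.
\]
We claim that
\begin{equation}\label{eq:convolution}
N_k(g) \leq \theta^k \exp\Bigl(\frac{\omega_G}{2}\bigl(kn - \abs{g}\bigr)\Bigr).
\end{equation}
This is clear for $k = 0$.
For the inductive step, write $N_{k+1}(g) = \sum_{u \in B(n)} N_k(u^{-1}g)$ and group the terms according to the integer $m = \lceil \abs{u^{-1}g} \rceil$, which takes at most $2n+2$ values.
The terms with a given $m$ contribute at most
\[
C_0 \exp\Bigl(\frac{\varepsilon n}{2} + \frac{\omega_G}{2}\bigl(n+m-\abs{g}\bigr)\Bigr) \cdot \theta^k \exp\Bigl(\frac{\omega_G}{2}(kn - m + 1)\Bigr).
\]
Summing over $m$ proves~\eqref{eq:convolution}.

Now let $s > \max\{\omega(H),\omega_G/2\}$.
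Since $N_k(h) = 0$ for $\abs{h} > kn$, the sum~\eqref{eq:diagonal} is at most
\[
\theta^k e^{skn} \sum_{h \in x^{-1}Hx} e^{-s\abs{h}},
\]
where the last series is finite and independent of $k$.
Hence the spectral measure of $M_H(n)$ at each basis vector is supported in $[-\theta e^{sn},\theta e^{sn}]$.
It follows that $\norm{M_H(n)} \leq \theta e^{sn}$.
Letting $s$ decrease to $\max\{\omega(H),\omega_G/2\}$ proves 2).
\end{proof}

\subsection{Cutting along hyperplanes}
For the rest of this section we assume that $G$ is compact special and that its action on $Y$ satisfies the ball intersection condition.
A set $\W$ of hyperplanes partitions the vertices of $Q$ into \emph{$\W$-regions}, where two vertices lie in the same region if no hyperplane of $\W$ separates them.
If $\W$ is invariant under a subgroup $K \leq G$, then $K$ permutes the regions, and we write $K_D$ for the stabilizer of a region $D$.

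\begin{proposition}\label{prop:cutting}
For every $\varepsilon > 0$ there is some $R > 0$ with the following property.
Let $K \leq G$, and let $\W$ be a $K$-invariant set of hyperplanes whose pairwise distances are greater than $R$.
Suppose that $s \geq \omega_G/2$ and that $\omega(K_D) \leq s$ for every $\W$-region $D$.
Then $\omega(K) \leq s + \varepsilon$.
\end{proposition}
\begin{proof}
We may assume that $s \leq \omega_G$.
Fix a vertex $v$ of $Q$.
For $x,y \in G$ we write $x \sim y$ if $xv$ and $yv$ lie in the same $\W$-region.
Since this relation is $K$-invariant, we can define an operator $T(n)$ on $\ell^2(K \backslash G)$ by
\[
(T(n)\varphi)(Kx) = \sum_{u \in B(n),\ xu \sim x} \varphi(Kxu).
\]
For a region $D$, let $G[D] = \Set{x \in G}{xv \in D}$.
Then $K \backslash G$ is the disjoint union of the sets $K_D \backslash G[D]$, where $D$ runs through representatives of the $K$-orbits of regions.
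The operator $T(n)$ is block diagonal for this decomposition.
Its block on $K_D \backslash G[D]$ is the compression of $M_{K_D}(n)$ to the subset $K_D \backslash G[D]$ of $K_D \backslash G$.
By Lemma~\ref{lem:operator} we therefore have
\begin{equation}\label{eq:truncated}
\norm{T(n)} \leq C e^{(s + \varepsilon/2)n}
\end{equation}
for all $n \geq 0$, where $C$ does not depend on $K$, $\W$ or $s$.

Let $n > 2\rho$ be an integer, to be chosen below, and let $R$ be twice the diameter of the finite set $B(n+\rho)v$.
Let $x \in G$.
A hyperplane that separates two vertices of $xB(n+\rho)v$ is dual to an edge within distance $R/2$ of $xv$.
Thus at most one hyperplane of $\W$ does so, and $xB(n+\rho)v$ meets at most two regions.

Consider some $u \in B(n)$.
Following a geodesic from $o$ to $uo$, we find elements $1 = u_0,u_1,\ldots,u_n = u$ with
\[
\abs{u_i} \leq i + \rho, \qquad \abs{u_i^{-1}u} \leq n - i + \rho, \qquad \abs{u_i^{-1}u_{i+1}} \leq 2\rho + 1.
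\]
Suppose that $xu \not\sim x$, and let $i < n$ be maximal with $xu_i \sim x$.
As only two regions are involved, we have $xu_{i+1} \sim xu$.
The factorization $u = u_i \cdot (u_i^{-1}u_{i+1}) \cdot (u_{i+1}^{-1}u)$ thus yields the inequality
\[
M_K(n) \leq T(n) + \sum_{i=0}^{n-1} T(i+\rho)\, M_K(2\rho+1)\, T(n-i+\rho)
\]
between matrix entries.
All entries are non-negative, so~\eqref{eq:truncated} gives
\[
\norm{M_K(n)} \leq C'(n+1)\, e^{(s+\varepsilon/2)n},
\]
where $C'$ does not depend on $K$, $\W$, $s$ or $n$.
By the first part of Lemma~\ref{lem:operator},
\[
\omega(K) \leq \frac{\log(C'(n+1)) + (s+\varepsilon/2)n}{n - 2\rho}.
\]
It remains to choose $n$ so large that the right-hand side is at most $s + \varepsilon$ for all $s \in [0,\omega_G]$.
\end{proof}

\begin{corollary}\label{cor:upper}
For every $\alpha \in (\omega_G/2,\omega_G]$ and every $\varepsilon > 0$ there is a convex subgroup $L \leq G$ with $\alpha - \varepsilon \leq \omega(L) < \alpha$.
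\end{corollary}
\begin{proof}
We may assume that $\varepsilon < \alpha - \omega_G/2$.
Let $R$ be as in Proposition~\ref{prop:cutting}, and let $\Gamma$ be given by Lemma~\ref{lem:collars}.
Let $\W_1,\ldots,\W_r$ be the $\Gamma$-orbits of hyperplanes.
For $0 \leq j \leq r$, we refer to the $(\W_1 \cup \ldots \cup \W_j)$-regions as \emph{$j$-pieces}.
Every $j$-piece $C$ spans a convex subcomplex.
Two vertices of $C$ in the same $\Gamma$-orbit lie in the same $\Gamma_C$-orbit, so $\Gamma_C$ is a convex subgroup.
Since there are only finitely many $\Gamma$-orbits of $j$-pieces, we can define
\[
s_j = \max \Set{\omega(\Gamma_C)}{C \text{ is a $j$-piece}}.
\]
There is only one $0$-piece, and the $r$-pieces are single vertices.
Thus $s_0 = \omega_G$ and $s_r = 0$.
We claim that
\begin{equation}\label{eq:small-steps}
s_{j-1} \leq \max\{s_j,\omega_G/2\} + \varepsilon \qquad \text{for } 1 \leq j \leq r.
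\end{equation}
Let $C$ be a $(j-1)$-piece and let $K = \Gamma_C$.
Let $\W$ be the set of hyperplanes in $\W_j$ that cross $C$.
This set is $K$-invariant, and its elements have pairwise distances greater than $R$.
Every $\W$-region $D$ meets $C$, because a vertex and its nearest vertex in $C$ lie in the same $\W$-region.
The intersection $D \cap C$ is a $j$-piece that is preserved by $K_D$.
Hence $\omega(K_D) \leq s_j$, and~\eqref{eq:small-steps} follows from Proposition~\ref{prop:cutting}.

Let $j$ be minimal with $s_j < \alpha$.
Then $j \geq 1$ and $\alpha \leq s_{j-1}$.
Since $\omega_G/2 + \varepsilon < \alpha$, it follows from~\eqref{eq:small-steps} that $s_j \geq \alpha - \varepsilon$.
\end{proof}

\section{Realization of growth exponents}

We now treat the lower half of the interval, and then pass from a dense set of exponents to all exponents.
Until the proof of Theorem~\ref{introthm:main}, we assume that $G$ is torsion-free and contains a contracting element $f$.
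We use the notation $A$ and $c$ from Subsection~\ref{subsec:contracting}.

\subsection{Transverse subgroups}
For $g \notin \langle f \rangle$, let $D(g)$ be the radius of the smallest closed ball around $o$ that contains $\pi_A(gA)$ and $\pi_A(g^{-1}A)$.

\begin{lemma}\label{lem:pingpong}
Let $w = f^{n_0} g_1 f^{n_1} \cdots g_k f^{n_k}$, where $k \geq 1$ and $g_i \notin \langle f \rangle$.
Write $D_i = D(g_i)$ and $D_{k+1} = 0$.
Suppose that $\abs{f^{n_i}} > D_i + D_{i+1} + 2c$ for $1 \leq i \leq k$.
Then $\pi_A(wo)$ lies within distance $D_1 + c$ of $f^{n_0}o$, and
\[
\abs{w} \geq \sum_{i=1}^k \bigl(\abs{g_i} + \abs{f^{n_i}} - 4D_i - 4c\bigr).
\]
\end{lemma}
\begin{proof}
Let $w_i = g_if^{n_i} \cdots g_kf^{n_k}$ and $w_{k+1} = 1$.
We show by downward induction that $\pi_A(w_io)$ lies within distance $D_i + c$ of $o$.
This is trivial for $i = k+1$.
Suppose that it holds for $i+1$.
Then the projection of $w_io$ to the axis $g_iA$ lies within distance $D_{i+1}+c$ of $g_if^{n_i}o$, while the projection of $A$ to $g_iA$ lies within distance $D_i$ of $g_io$.
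These projections are more than $c$ apart.
By (C3), the set $\pi_A(\{w_io\} \cup g_iA)$ has diameter at most $c$, which completes the induction.
The first assertion follows by translating by $f^{n_0}$.

Next we apply (C1) to $x = g_i^{-1}o$ and $y = f^{n_i}w_{i+1}o$.
Their projections to $A$ lie within distance $D_i$ of $o$ and within distance $D_{i+1}+c$ of $f^{n_i}o$, respectively.
Hence
\[
\abs{w_i} = d(x,y) \geq \abs{g_i} + \abs{f^{n_i}} + \abs{w_{i+1}} - 2D_i - 2D_{i+1} - 3c.
\]
Finally, the first assertion gives $\abs{w} \geq d(wo,A) \geq \abs{w_1} - D_1 - c$.
Adding these inequalities proves the lemma.
\end{proof}

\begin{definition}
A subgroup $L \leq G$ is \emph{transverse} if $\pi_{gA}(Lo)$ is bounded for some $g \in G$.
\end{definition}

\begin{lemma}\label{lem:transverse}
Let $G$ be compact special.
Suppose that either $\langle f \rangle$ is a peripheral subgroup of a relatively hyperbolic structure on $G$, or that $Y$ is the $1$-skeleton of $Q$.
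Then every convex subgroup $L \leq G$ of infinite index is transverse.
\end{lemma}
\begin{proof}
We first observe that there is some $D > 0$ such that, for every $g \in G$ for which $\pi_{gA}(Lo)$ is unbounded, this projection lies within distance $D$ of $Lo$.
In the first case this follows from (R2), since any two points of $Lo$ are joined by a uniform quasi-geodesic that stays uniformly close to $Lo$.
In the second case it follows from (C1), since $Lo$ has finite Hausdorff distance from a convex subcomplex.

Suppose that $\pi_{gA}(Lo)$ is unbounded.
Then $gf^i \in L\,B(D)$ for infinitely many $i \in \Z$.
Since $B(D)$ is finite, $L$ contains a non-trivial power of $gfg^{-1}$.
Thus $\pi_{gA}(Lo)$ is unbounded in both directions of the axis $gA$.
As $L$ is finitely generated, (C1) shows that this projection is coarsely connected, with a constant that does not depend on $g$.
It therefore contains a point within distance $D'$ of $go$, where $D'$ does not depend on $g$.
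We conclude that $g \in L\,B(D+D')$.
Since $L$ has infinite index, this fails for some $g \in G$.
\end{proof}

\subsection{The lower half of the interval}

\begin{lemma}\label{lem:lower}
For every $\alpha \in (0,\omega_G/2]$ and every $\varepsilon > 0$ there is a finitely generated, undistorted, transverse subgroup $L \leq G$ with $\alpha - \varepsilon \leq \omega(L) < \alpha$.
\end{lemma}
\begin{proof}
Let $n \geq 1$.
From each coset $u\langle f \rangle$ that meets $B(n)$ we choose an element $u$ for which $\abs{u}$ is minimal, so that $uo \in \pi_{uA}(o)$.
Each coset contains $O(n)$ elements of $B(n)$.
Draw an arrow from a chosen element $u'$ to a different chosen element $u$ if $\pi_{uA}(u'A)$ is not contained in the closed ball of radius $2c$ around $uo$.
In this case (C2) and (C1) show that every geodesic from $o$ to $u'o$ passes within distance $c$ of $uo$.
Hence $O(n)$ arrows start at each element.
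The resulting graph has average degree $O(n)$, so it contains an independent set $U \subseteq B(n)$ with
\[
\abs{U} \geq \frac{\abs{B(n)}}{c_0 n^2},
\]
where $c_0$ does not depend on $n$.
By construction, $D(u^{-1}u') \leq 2c$ for all distinct $u,u' \in U$.

Fix $u_0 \in U$, and let $F$ be the free group with basis $\Set{x_u}{u \in U \setminus \{u_0\}}$.
For $N \in \N$ define $\phi_N \colon F \to G$ by $\phi_N(x_u) = uf^Nu^{-1}$, and let $L_N$ be its image.
Write a non-trivial $x \in F$ as $x_{u_1}^{a_1} \cdots x_{u_k}^{a_k}$ with $a_i \neq 0$ and $u_i \neq u_{i-1}$.
With $g_i = u_{i-1}^{-1}u_i$ we have
\[
\phi_N(x) = u_0 \cdot g_1f^{Na_1} \cdots g_kf^{Na_k} \cdot u_k^{-1}.
\]
Choose $\tau > 0$ such that $\abs{f^m} \geq \tau\abs{m}$ for all $m \in \Z$, and put
\[
\ell_N(x) = \sum_{i=1}^k \bigl(\abs{g_i} + \abs{f^{Na_i}}\bigr) \geq \tau N \sum_{i=1}^k \abs{a_i}.
\]
Suppose that $\tau N > 24c$.
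Then Lemma~\ref{lem:pingpong} and (C1) show that $\pi_{u_0A}(L_No)$ is bounded, so that $L_N$ is transverse.
The same lemma gives
\begin{equation}\label{eq:lengths}
\Bigl(1 - \frac{12c}{\tau N}\Bigr)\ell_N(x) - 2n \leq \abs{\phi_N(x)} \leq \ell_N(x) + 2n.
\end{equation}
In particular $\phi_N$ is a quasi-isometric embedding, and hence injective.
Moreover $\omega(L_N) \to 0$ as $N \to \infty$.
Since
\[
\ell_{N+1}(x) \leq \ell_N(x) + \abs{f}\sum_{i=1}^k \abs{a_i} \leq \Bigl(1 + \frac{\abs{f}}{\tau N}\Bigr)\ell_N(x),
\]
it follows from~\eqref{eq:lengths} that
\[
\omega(L_{N+1}) \geq \Bigl(1 - \frac{12c}{\tau N}\Bigr)\Bigl(1 + \frac{\abs{f}}{\tau N}\Bigr)^{-1} \omega(L_N).
\]
The factor on the right does not depend on $n$, and $\omega(L_N) \leq \omega_G$.
We can therefore fix $N_0 > 24c/\tau$, independently of $n$, such that $\omega(L_{N+1}) \geq \omega(L_N) - \varepsilon$ for all $N \geq N_0$.

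Counting positive words in $F$ gives
\[
\omega(L_{N_0}) \geq \frac{\log(\abs{U} - 1)}{2n + N_0\abs{f}}.
\]
Thus $\omega(L_{N_0}) \geq \omega_G/2 - \varepsilon \geq \alpha - \varepsilon$ for a suitable large $n$.
We take $L = L_N$, where $N \geq N_0$ is minimal with $\omega(L_N) < \alpha$.
\end{proof}

\subsection{Passing to the limit}

\begin{lemma}\label{lem:limit}
Let $(L_j)_{j \geq 1}$ be transverse subgroups of $G$ such that $\omega(L_j) < \alpha$ for all $j$ and $\omega(L_j) \to \alpha$.
Then there is a subgroup $K \leq G$ with $\omega(K) = \alpha$.
\end{lemma}
\begin{proof}
After conjugating $L_j$ and using (C1), we may assume that $\pi_A(L_jo)$ is bounded.
Then $L_j \cap \langle f \rangle$ is trivial.
By (C2) there is some $E_j$ with $D(l) \leq E_j$ for all $l \in L_j \setminus \{1\}$.
Since $\omega(L_j) < \alpha$, we can choose $t_j > E_j + 2c$ so large that
\[
p_j = \sum_{l \in L_j} \exp\bigl(-\alpha(\abs{l} + t_j - 4E_j - 4c)\bigr) \leq 2^{-j-1}.
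\]
Put $t_0 = 0$.
We inductively choose integers $0 = N_0 < N_1 < N_2 < \ldots$ such that $\abs{f^{N_j - N_i}} \geq t_i + t_j$ whenever $i \neq j$.
Let $K$ be the group generated by the subgroups $f^{N_j}L_jf^{-N_j}$ with $j \geq 1$.
Clearly $\omega(K) \geq \sup_j \omega(L_j) = \alpha$.

Every non-trivial element of $K$ has the form
\[
w = f^{N_{j_1}}\, l_1\, f^{N_{j_2} - N_{j_1}}\, l_2 \cdots l_k\, f^{-N_{j_k}},
\]
where $l_i \in L_{j_i} \setminus \{1\}$ and $j_i \neq j_{i+1}$.
By Lemma~\ref{lem:pingpong},
\[
\abs{w} \geq \sum_{i=1}^k \bigl(\abs{l_i} + t_{j_i} - 4E_{j_i} - 4c\bigr).
\]
It follows that
\[
\sum_{w \in K} e^{-\alpha\abs{w}} \leq \sum_{k \geq 0} \Bigl(\sum_{j \geq 1} p_j\Bigr)^k \leq 2,
\]
and hence $\omega(K) \leq \alpha$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{introthm:main}]
There is nothing to prove if $\omega_G = 0$, so we assume that $\omega_G > 0$.
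In case 1) we pass to a subgroup of finite index and assume that $G$ is compact special.
It is still hyperbolic relative to virtually abelian subgroups, which are proper because $\omega_G > 0$.
Let $f$ be as in (R3).

In case 2) we write $G$ as a direct product of directly indecomposable right-angled Artin groups.
Each factor is isometrically embedded, and $\omega_G$ is the largest of their growth exponents.
We may therefore assume that $G$ is indecomposable and non-cyclic, so that it contains a contracting element $f$.
Here $G$ is the fundamental group of its Salvetti complex, which is special, and $Y$ is the $1$-skeleton of the universal cover $Q$.

In both cases the ball intersection condition holds by Lemma~\ref{lem:ball}.
Let $\alpha \in (0,\omega_G]$.
We claim that there are finitely generated, undistorted, transverse subgroups $L_j$ with $\omega(L_j) < \alpha$ and $\omega(L_j) \to \alpha$.
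For $\alpha \leq \omega_G/2$ this is Lemma~\ref{lem:lower}.
For $\alpha > \omega_G/2$ we take the convex subgroups from Corollary~\ref{cor:upper}.
They have infinite index because their growth exponents are smaller than $\omega_G$, so they are transverse by Lemma~\ref{lem:transverse}.
This proves the claim, and with it the density statement.
Lemma~\ref{lem:limit} now shows that $\alpha \in \Spec(G,Y)$.
Finally, $0$ is the growth exponent of the trivial subgroup.
\end{proof}

\section{Applications}

We first derive the two corollaries from the introduction.

\begin{proof}[Proof of Corollary~\ref{introcor:limit}]
A hyperbolic group that acts geometrically on a $\mathrm{CAT}(0)$ cube complex is virtually compact special by Agol's theorem~\cite{Agol13}.
This covers closed hyperbolic $3$-manifolds by~\cite{BW12}.
Limit groups and fundamental groups of cusped hyperbolic $3$-manifolds of finite volume are virtually compact special by~\cite{Wise21}.
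They are hyperbolic relative to virtually abelian subgroups; for limit groups this is proved in~\cite{Alibegovic05,Dahmani03}.
Applying Theorem~\ref{introthm:main} to the Cayley graph, we obtain a subgroup $H$ with $e(H,X) = a$.
The limit exists by~\cite[Theorem~1.4]{Schesler}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{introcor:kleinian}]
The hyperbolic group $G = \pi_1(M)$ is virtually compact special by~\cite{BW12,Agol13} if $n = 3$, and by~\cite{BHW11} in the arithmetic case.
Its action on $\mathbb{H}^n$ is geometric with $\omega_G = n-1$, so 1) follows from Theorem~\ref{introthm:main}.
A finitely generated undistorted subgroup $H$ of $G$ is convex cocompact, and its limit set has Hausdorff dimension $\omega(H)$ by~\cite{Sullivan79}.
This gives 2).
If $H \leq G$ satisfies $\omega(H) \geq (n-1)/2$, then the bottom of the spectrum of $H \backslash \mathbb{H}^n$ equals $\omega(H)(n-1-\omega(H))$, see~\cite{Sullivan87}.
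Thus 3) follows from 1).
\end{proof}

The uniformity in Lemma~\ref{lem:operator} also lets us transfer the gap of a group with property~(T) to the interior of the spectrum of a larger group.

\begin{proof}[Proof of Theorem~\ref{introthm:gaps}]
Let $P$ be an infinite hyperbolic group with property~(T), such as a cocompact lattice in $\mathrm{Sp}(2,1)$.
Let $S$ be a finite symmetric generating set of $P$ that contains $1$, and let $\lambda = e(P,S) > 1$.
By~\cite{CDS18}, the numbers $e(H,S)$ for subgroups $H \leq P$ of infinite index are bounded away from $\lambda$.
Lemmas~\ref{lem:ball} and~\ref{lem:operator} therefore provide $C > 0$ and $1 < \mu < \lambda$ such that
\begin{equation}\label{eq:kazhdan}
\norm{M_H(m)} \leq C\mu^m
\end{equation}
for all $m \in \N$ and all $H \leq P$ of infinite index.
Choose $q \in \N$ with $\mu^{q+k} < \lambda^{q+1}$.
For $m \in \N$ put $m_i = (q+i)m$ and
\[
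b_i = \sum_{j=1}^{i-1} \abs{S^{m_j}} + \sum_{j=i}^k C\mu^{m_j} \qquad (1 \leq i \leq k).
\]
Since $\abs{S^{m_j}} = \lambda^{m_j + o(m)}$, we can fix $m$ so large that $b_i < \lambda^{m_i}$ for all $i$.

Let $(P_i,S_i)$ be copies of $(P,S)$.
Consider the hyperbolic group $G = P_1 \ast \ldots \ast P_k$ with the generating set $X = S_1^{m_1} \cup \ldots \cup S_k^{m_k}$.
As $P_i$ is a free factor, we have $e(P_i,X) = \lambda^{m_i}$.

Let $K \leq G$ and $1 \leq i \leq k$.
If $K$ contains a subgroup of finite index in a conjugate of some $P_j$ with $j \geq i$, then $e(K,X) \geq \lambda^{m_i}$.
Suppose that this is not the case.
Let $T_j$ be the operator on $\ell^2(K \backslash G)$ that sums the right translations by the elements of $S_j^{m_j}$.
For $j \geq i$ all orbits of $P_j$ on $K \backslash G$ are infinite, so $T_j$ is a direct sum of operators to which~\eqref{eq:kazhdan} applies.
Hence $\norm{T_1 + \ldots + T_k} \leq b_i$.
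The diagonal entry of $(T_1 + \ldots + T_k)^n$ at the coset $K$ is at least $\beta^X_K(n)$.
Thus $e(K,X) \leq b_i$.

We have shown that no subgroup has a relative exponential growth rate in any of the intervals $(b_i,\lambda^{m_i})$.
Consequently the $k+1$ numbers $0, m_1\log\lambda, \ldots, m_k\log\lambda$ lie in distinct connected components of the growth spectrum.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol13}
I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{Alibegovic05}
E.~Alibegovi\'c, \emph{A combination theorem for relatively hyperbolic groups}, Bull. London Math. Soc. \textbf{37} (2005), 459--466.

\bibitem{BC12}
J.~Behrstock and R.~Charney, \emph{Divergence and quasimorphisms of right-angled Artin groups}, Math. Ann. \textbf{352} (2012), 339--356.

\bibitem{BHW11}
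N.~Bergeron, F.~Haglund, and D.~T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. (2) \textbf{83} (2011), 431--448.

\bibitem{BW12}
N.~Bergeron and D.~T. Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. \textbf{134} (2012), 843--859.

\bibitem{Bowen15}
L.~Bowen, \emph{Cheeger constants and $L^2$-Betti numbers}, Duke Math. J. \textbf{164} (2015), 569--615.

\bibitem{BCGNW09}
J.~Brodzki, S.~J. Campbell, E.~Guentner, G.~A. Niblo, and N.~J. Wright, \emph{Property A and $\mathrm{CAT}(0)$ cube complexes}, J. Funct. Anal. \textbf{256} (2009), 1408--1431.

\bibitem{Cohen82}
J.~M. Cohen, \emph{Cogrowth and amenability of discrete groups}, J. Funct. Anal. \textbf{48} (1982), 301--309.

\bibitem{Coulon22}
R.~Coulon, \emph{Patterson--Sullivan theory for groups with a strongly contracting element}, arXiv:2206.07361.

\bibitem{CDS18}
R.~Coulon, F.~Dal'Bo, and A.~Sambusetti, \emph{Growth gap in hyperbolic groups and amenability}, Geom. Funct. Anal. \textbf{28} (2018), 1260--1320.

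\bibitem{CDST}
R.~Coulon, R.~Dougall, B.~Schapira, and S.~Tapie, \emph{Twisted Patterson--Sullivan measures and applications to amenability and coverings}, arXiv:1809.10881.

\bibitem{CLWY26}
R.~Coulon, M.~Louvaris, D.~T. Wise, and G.~Yehuda, \emph{On the growth spectrum of hyperbolic groups}, arXiv:2607.02147.

\bibitem{Dahmani03}
F.~Dahmani, \emph{Combination of convergence groups}, Geom. Topol. \textbf{7} (2003), 933--963.

\bibitem{DOP00}
F.~Dal'Bo, J.-P. Otal, and M.~Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. \textbf{118} (2000), 109--124.

\bibitem{Drutu09}
C.~Dru\c{t}u, \emph{Relatively hyperbolic groups: geometry and quasi-isometric invariance}, Comment. Math. Helv. \textbf{84} (2009), 503--546.

\bibitem{DS05}
C.~Dru\c{t}u and M.~Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, with an appendix by D.~Osin and M.~Sapir, Topology \textbf{44} (2005), 959--1058.

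\bibitem{Genevois20}
A.~Genevois, \emph{Contracting isometries of $\mathrm{CAT}(0)$ cube complexes and acylindrical hyperbolicity of diagram groups}, Algebr. Geom. Topol. \textbf{20} (2020), 49--134.

\bibitem{Grigorchuk80}
R.~I. Grigorchuk, \emph{Symmetrical random walks on discrete groups}, Multicomponent random systems, Adv. Probab. Related Topics, vol.~6, Dekker, New York, 1980, pp.~285--325.

\bibitem{HW08}
F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{LWY24}
M.~Louvaris, D.~T. Wise, and G.~Yehuda, \emph{Density of growth-rates of subgroups of a free group and the non-backtracking spectrum of the configuration model}, preprint, 2024.

\bibitem{Olshanskii17}
A.~Yu. Olshanskii, \emph{Subnormal subgroups in free groups, their growth and cogrowth}, Math. Proc. Cambridge Philos. Soc. \textbf{163} (2017), 499--531.

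\bibitem{Osin06b}
D.~V. Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. \textbf{16} (2006), 99--118.

\bibitem{Osin06}
D.~V. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006), no.~843.

\bibitem{Schesler}
E.~Schesler, \emph{Bounded subgroups of relatively finitely presented groups}, arXiv preprint, 2022.

\bibitem{Sisto13}
A.~Sisto, \emph{Projections and relative hyperbolicity}, Enseign. Math. (2) \textbf{59} (2013), 165--181.

\bibitem{Sisto18}
A.~Sisto, \emph{Contracting elements and random walks}, J. Reine Angew. Math. \textbf{742} (2018), 79--114.

\bibitem{SY26}
A.~Skenderi and G.~Yehuda, \emph{Growth gaps and generating sets}, arXiv:2608.19101.

\bibitem{Sullivan79}
D.~Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{50} (1979), 171--202.

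\bibitem{Sullivan87}
D.~Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. \textbf{25} (1987), 327--351.

\bibitem{Timar26}
\'A.~Tim\'ar, \emph{Density of growth rates of subgroups of a free group -- an alternative proof}, arXiv:2601.12620.

\bibitem{Wise21}
D.~T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies, vol.~209, Princeton University Press, 2021.

\bibitem{Yang19}
W.~Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. IMRN (2019), no.~23, 7259--7323.

\end{thebibliography}

\end{document}
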